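\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\K}{\mathsf K}
\newcommand{\KK}{\mathbb K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
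\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\vol}{vol}

\title[Frobenius--stable Nadel vanishing]{Frobenius--stable Nadel vanishing and the $\Fp$-rationality of klt singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming resolution of singularities, we prove a Frobenius--stable Nadel vanishing theorem in every dimension and every positive characteristic. Under the same assumption, it follows that klt singularities are $\Fp$-rational and that Frobenius is nilpotent on the higher direct images of the structure sheaf under a morphism of Fano type. Both statements were conjectured by Baudin, Bernasconi and Kawakami. The proof does not use the Minimal Model Program.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

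In characteristic $0$, the Nadel vanishing theorem says that the multiplier ideal of a pair $(X,\Delta)$ has no higher direct images under a projective morphism for which $-(K_X+\Delta)$ is nef and big. Two basic facts of birational geometry belong to this circle of ideas: the structure sheaf of a variety of Fano type has no higher cohomology, and klt singularities are rational \cite{Elk81}.

Both facts are false in characteristic $p>0$. There are klt threefold singularities which are not rational \cite{CT19}, and there is a smooth Fano fourfold with $H^1(X,\cO_X)\neq0$ \cite{WW26}. Baudin, Bernasconi and Kawakami proposed that the offending classes are always killed by a power of Frobenius. Following them, we write $\mathcal M\sim_F0$ when Frobenius acts nilpotently on $\mathcal M$. A normal scheme $X$ has \emph{$\Fp$-rational singularities} if it has a projective resolution $\pi\colon Y\to X$ with $R^i\pi_*\cO_Y\sim_F0$ for $i>0$.

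\begin{conjecture}[{\cite[Conjecture 4.1]{BBK}}]\label{conj}
Let $k$ be an $F$-finite field of characteristic $p>0$.
\begin{enumerate}
\item If $f\colon X\to Z$ is a morphism of Fano type over $k$, then $R^if_*\cO_X\sim_F0$ for $i>0$.
\item A local ring of klt type, essentially of finite type over $k$, has $\Fp$-rational singularities.
\end{enumerate}
\end{conjecture}

We prove that this conjecture follows from resolution of singularities alone.

\begin{theorem}[see Section \ref{s:appl}]\label{thm:main}
Assume resolution of singularities in characteristic $p$, in the form of Hypothesis \ref{hyp}. Then Conjecture \ref{conj} holds in every dimension.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item In \cite{BBK}, the first part of the conjecture is proved for surfaces, and for threefolds over perfect fields with $p>3$. The second part is proved in dimension $3$, and in dimension $4$ over perfect fields with $p>5$, assuming log resolutions. These results rest on the Minimal Model Program (MMP).
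\item Analogous statements with rational Witt vector coefficients are known for smooth Fano varieties \cite{Esn03} and in low dimensions \cite{GNT19,NT20}. They do not see $p$-torsion, which is part of what Conjecture \ref{conj} has to exclude.
\item Theorem \ref{thm:main} is conditional. Note that the second part of the conjecture itself asserts the existence of a resolution. We also apply Hypothesis \ref{hyp} to auxiliary varieties of dimension larger than $\dim X$.
\end{enumerate}
\end{remark}

Our induction passes through pairs which are not klt, and it gives a stronger result.

\begin{theorem}[Theorem \ref{thm:relative}]\label{thm:nadel}
Assume Hypothesis \ref{hyp}. Let $f\colon X\to Z$ be a projective morphism of varieties over an algebraically closed field of characteristic $p$. Let $(X,\Delta)$ be a pair such that $-(K_X+\Delta)$ is $f$-nef and $f$-big, and let $\mathcal I$ be the ideal sheaf of the reduced non-klt locus. Then
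\[R^if_*\mathcal I\sim_F0\qquad\text{for all }i>0.\]
\end{theorem}

This is an integral counterpart of the Witt Nadel vanishing theorem which Nakamura and Tanaka proved for threefolds \cite{NT20}.

The Frobenius--stable Grauert--Riemenschneider (GR) vanishing asks that the Cartier operator be nilpotent on $R^i\pi_*\omega_Y$ for $i>0$. The main theorem of \cite{BBK} is that it can fail for terminal singularities. Theorem \ref{thm:main} determines exactly when it holds for klt singularities, and it has some global consequences as well.

\begin{corollary}\label{cor:intro}
Assume Hypothesis \ref{hyp}, and let $X$ be a variety over an $F$-finite field $k$.
\begin{enumerate}
\item If $X$ is of klt type, then it satisfies Frobenius--stable GR vanishing if and only if it is Cohen--Macaulay up to nilpotence. In particular, strongly $F$-regular singularities satisfy Frobenius--stable GR vanishing.
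\item If $k$ is finite and $X$ is projective, geometrically connected and of Fano type, then $\#X(k)\equiv1\pmod p$.
\item If $(X,\Delta)$ is a projective klt pair with $K_X+\Delta\sim_\bQ0$, and $L$ is a big and globally generated line bundle, then $F^e\colon H^i(X,L)\to H^i(X,L^{p^e})$ is zero for $i>0$ and $e\gg0$.
\end{enumerate}
\end{corollary}

\subsection{The method}

We work with \'etale cohomology with $\Fp$-coefficients on a log resolution. By increasing the boundary, we add the components of a fibre to the non-klt locus one at a time. We show that the first component is acyclic and that the later ones do not change the cohomology. Orderings of this kind are familiar in characteristic $0$, for instance from \cite{HM07}; compare also \cite{dFKX17}. Three tools replace the MMP and the vanishing theorems.

The first is a vanishing theorem for varieties whose tangent bundle is positive along complete intersection curves (Theorem \ref{thm:curves}). As in the work of Graber, Harris and Starr \cite{GHS03}, we deform a map from a reducible curve together with the moduli of the curve. We choose a family of Kummer covers whose marked points collide along an ample divisor, so that a Lefschetz argument applies.

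The second is a dichotomy (Theorem \ref{thm:dichotomy}). Either a finite purely inseparable cover has positive tangent bundle, or some rational function has all its $p$-power roots in covers with almost nef direct image. The covers, and the use of the second fundamental form to produce foliations, follow Jovinelly, Lehmann and Riedl \cite{JLR26}, who treat globally $F$-regular varieties. In our setting the tower of covers can be infinite, and we control it by a jet count in the style of \cite{Bos01,BM16}.

The third is an iteration of the trace of Frobenius (Section \ref{s:trace}). It combines the induction of Siu and P\u aun for plurigenera \cite{Siu98,Pau07} with the lifting of traces from a divisor, as in \cite{Sch14}. It gives an extension theorem, which passes our hypotheses to divisors. It also gives an inequality in the spirit of \cite{Pat14}, which turns the function in the dichotomy into a useful fibration.

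\subsection{Organisation of the article}
Section \ref{s:prelim} introduces the log smooth pairs on which the induction runs. The three tools are developed in Sections \ref{s:curves}, \ref{s:slopes} and \ref{s:trace}. They are combined in Section \ref{s:main}, first over a point and then over a base, to prove Theorem \ref{thm:nadel}. Section \ref{s:appl} deduces Theorem \ref{thm:main} and Corollary \ref{cor:intro}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notations}
\begin{enumerate}
\item Until Section \ref{s:appl}, the field $k$ is algebraically closed of characteristic $p>0$. The letters $q,Q,Q'$ denote powers of $p$.
\item A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\bQ$-divisor with $K_X+\Delta$ $\bQ$-Cartier. A projective morphism $f\colon X\to Z$ is \emph{of Fano type} if $-(K_X+\Delta)$ is $f$-ample for some klt pair $(X,\Delta)$.
\item We write $R\Gamma(V)$ and $R\Gamma_c(V)$ for \'etale cohomology with $\Fp$-coefficients. A proper scheme $V$ is \emph{acyclic} if $R\Gamma(V)=\Fp$. For $V$ proper, $H^i(V,\Fp)$ is the group of Frobenius-fixed elements of $H^i(V,\cO_V)$. Thus projective spaces are acyclic, and $R\Gamma_c(V\times\bA^1)=0$ for every $V$. Birational morphisms of smooth projective varieties preserve $R\Gamma$ by \cite{CR11}.
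\item Let $f\colon X\to Z$ be proper, let $\mathcal I$ be the ideal sheaf of a closed subscheme of $X$, and let $j$ be the inclusion of its complement. By the Riemann--Hilbert correspondence (\cite{BP09}, \cite[Theorem 2.7]{BBK}), $R^if_*\mathcal I\sim_F0$ if and only if $R^if_*j_!\Fp=0$.
\item For $q=p^e$, the trace of Frobenius is denoted by $\Tr_q\colon F^e_*\omega\to\omega$.
\item The canonical section of an effective divisor $D$ is $1_D$. We often write $D$ for its support. A product of spaces of sections means the span of the products.
\end{enumerate}

\subsection{Resolution of singularities}

Let $D$ be an snc divisor on a regular variety. A sequence of blow-ups is \emph{admissible} if each centre is regular and has simple normal crossings with the union of the preimage of $D$ and the earlier exceptional divisors.

\begin{hypothesis}\label{hyp}
Over every $F$-finite field of characteristic $p$, the following hold.
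\begin{enumerate}
\item Every variety has a projective resolution of singularities.
\item Given an snc divisor $D$ and a non-zero ideal sheaf $\mathfrak a$ on a regular variety, there is an admissible sequence of blow-ups after which $\mathfrak a$ defines a divisor whose union with the preimage of $D$ and the exceptional locus is snc.
\end{enumerate}
\end{hypothesis}

We assume Hypothesis \ref{hyp} for the rest of the article. It is not used in Sections \ref{s:curves} and \ref{s:trace}.

\subsection{Log Fano models}

Let $Y$ be a smooth variety and let $\Delta$ be a $\bQ$-divisor with snc support and arbitrary coefficients. We always write
\[\lfloor\Delta\rfloor=S-N,\]
where $S$ and $N$ are effective and have no common component. So $S$ is supported on the components with coefficient at least $1$, and $N$ on those with negative coefficient. Let $j_\Delta\colon Y\setminus S\to Y$ be the inclusion. A \emph{perturbation} of $\Delta$ is obtained by adding a sufficiently small effective $\bQ$-divisor, keeping the support snc. It changes neither $S$ nor $N$.

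\begin{definition}
We call $(Y,\Delta)$ a \emph{log Fano model} over an affine variety $Z$ if $Y$ is projective over $Z$ and $-(K_Y+\Delta)$ is ample. If $Z=\Spec k$, we call it a \emph{projective} log Fano model.
\end{definition}

\begin{lemma}\label{lem:blowup}
Let $\pi\colon Y'\to Y$ be an admissible sequence of blow-ups for the support of $\Delta$, and put $K_{Y'}+\Delta'=\pi^*(K_Y+\Delta)$. Then $R\pi_*j_{\Delta'!}\Fp=j_{\Delta!}\Fp$. If $(Y,\Delta)$ is a log Fano model, then so is a perturbation of $(Y',\Delta')$ by an exceptional divisor.
\end{lemma}

\begin{proof}
The second assertion holds because there is an effective exceptional $\pi$-antiample divisor. For the first, consider one blow-up and a closed point $y$ of its centre. In local coordinates, the centre is $x_1=\dots=x_c=0$ and $\Delta=\sum(1-a_i)\{x_i=0\}$. The exceptional divisor has coefficient $1-(a_1+\dots+a_c)$.

If $y\notin S$, the fibre $\bP^{c-1}$ misses $S'$. Suppose that $y\in S$ and that the fibre is not contained in $S'$. Then some, but not all, of $a_1,\dots,a_c$ are non-positive. So the complement of $S'$ in the fibre is $\mathbb G_m^r\times\bA^s$ with $s\geq1$. We conclude by proper base change.
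\end{proof}

The divisor $N$ is exceptional at the start of our induction, but this property is lost along the way. The following conditions replace it.

\begin{definition}\label{def:rigid}
Let $Y$ be smooth and projective over an affine variety, with an ample divisor $A$.
\begin{enumerate}
\item We say that $N$ is \emph{rigid} if there is $C$ such that $H^0(Y\setminus N,mA)=H^0(Y,m(A+CN))$ for all $m\geq1$.
\item Let $E$ be either $Y$ or a prime divisor not contained in $S+N$. We say that $S$ is \emph{bounded on $E$} if there is $C$ with the following property. For all $m\geq1$, every $u\in H^0(Y\setminus N,mA)$ with $u|_E\neq0$ has order at most $Cm$ along at least one component of $S$. In particular, this forces $S\neq0$.
\end{enumerate}
\end{definition}

If either condition holds for $A$, it holds with any other divisor in place of $A$. Pushing sections forward, we see that boundedness passes from $(Y,\Delta)$ to the pair $(Y',\Delta')$ of Lemma \ref{lem:blowup}, with $E$ replaced by its strict transform.

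\begin{lemma}\label{lem:separate}
Let $(Y,E+\Delta)$ be a log Fano model, where $E$ is zero or a prime divisor not occurring in $\Delta$. After a perturbation of $\Delta$ along $S$, there is a sequence of blow-ups of intersections of two boundary components other than $E$ such that the crepant pull-back $E'+\Delta'$ satisfies $S'\cap N'=\emptyset$.
\end{lemma}

\begin{proof}
Perturb so that the components of $S$ have negative log discrepancy. Blowing up the intersection of two components adds their log discrepancies. Consider the pairs of components which meet and whose log discrepancies have opposite signs. Order them lexicographically by the larger and then the smaller absolute value, and blow up a maximal pair. This removes that pair and creates only smaller ones. The log discrepancies have a common denominator, so after finitely many steps the components with negative log discrepancy are disjoint from those with positive log discrepancy.

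All exceptional divisors lie over $S$. Now decrease the initial perturbation very slightly. The exceptional divisors of log discrepancy $0$ acquire a small positive one, so they belong to neither $S'$ nor $N'$. The other signs are unchanged.
\end{proof}

\section{Vanishing from curves with positive tangent bundle}\label{s:curves}

The goal of this section is the following criterion.

\begin{theorem}\label{thm:curves}
Let $g\colon T\to Y$ be a morphism of smooth projective varieties, with $d=\dim T\geq1$, and let $A$ be ample on $T$. Suppose that there are line bundles $L_1,\dots,L_r$ on $T$ with $L_a\cdot A^{d-1}>0$ and a generically surjective map $\bigoplus L_a\to g^*\mathcal T_Y$. Then $g^*\colon H^i(Y,\Fp)\to H^i(T,\Fp)$ is zero for every $i>0$.
\end{theorem}

\subsection{A Lefschetz lemma for cyclic covers}

Let $V$ be a normal variety. Its parameter test module $\tau\subset\omega_V$ is, on each affine open set, the smallest non-zero submodule stable under $\Tr_p$. It equals $\omega_V$ on the smooth locus \cite{BST15}. For a non-zero function $a$, the modules $\Tr_q(a\tau)$ increase with $q$ and their union is stable. Hence $\Tr_q(a\tau)=\tau$ for $q\gg0$.

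\begin{lemma}\label{lem:lefschetz}
Let $V\to B$ be a projective surjection from a normal variety to a smooth variety, with $\dim V-\dim B>i$, and let $\cL$ be relatively ample. Let $\cU\to V\times\bA^1$ be \'etale, with $\cU$ irreducible, and let $c\colon V\to\cU$ be a section over $V\times\{0\}$. Let $\ell\geq2$ be prime to $p$, let $u\in H^0(\cU,\cL^\ell)$, and let $\cD\to\cU$ be the cyclic cover $y^\ell=u$. Assume the following.
\begin{enumerate}
\item The closed set $V_0$ of points $v$ such that $u|_{\cU_v}$ has order at least $\ell$ at $c(v)$ has codimension at least $i+2$.
\item $T$ is a subvariety of the smooth locus of $V$, and $c^*u|_T=1$ for a trivialisation of $\cL|_T$.
\item $\varphi\colon\cD\dashrightarrow Y$ is a rational map to a projective variety, defined over a neighbourhood of $T$ in $V$.
\end{enumerate}
For $\zeta\in\mu_\ell$, let $\varphi_\zeta\colon T\to Y$ be the restriction of $\varphi$ to the section $y=\zeta$ over $c(T)$. Then, for every $\theta\in H^i(Y,\cO_Y)$, a power of Frobenius kills $\sum_\zeta\zeta^{-1}\varphi_\zeta^*\theta$.
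\end{lemma}

\begin{proof}
Let $z$ be the coordinate on $\bA^1$. Let $\widetilde\cD$ be the normalisation of the closure of the graph of $\varphi$, and let $\rho\colon\widetilde\cD\to\cU$ be the projection. Put
\[\mathcal H=\{\eta\in\omega_\cU\otimes\cL\mid \eta/y\in\rho_*\omega_{\widetilde\cD}\}.\]
This is a non-zero coherent subsheaf. After trivialising $\cL$, it is stable under $\eta\mapsto\Tr_q(u^{(q-1)/\ell}\eta)$ for $q\equiv1\pmod\ell$, because $\rho_*\omega_{\widetilde\cD}$ is stable under the trace.

We claim that $\mathcal H\supset\tau\otimes\omega_{\cU/V}\otimes\cL$ near $c(V\setminus V_0)$. Complete at $c(v)$, for a closed point $v\notin V_0$. By Weierstrass preparation, $u$ is a unit times a monic polynomial $u_0\in\widehat\cO_{V,v}[z]$ of degree less than $\ell$. The completion of $\mathcal H$ is stable under $\Tr_q(u_0^{(q-1)/\ell}\,\cdot\,)$. Since $\cU$ is \'etale over $V\times\bA^1$, there is a non-zero polynomial $a\in\cO_{V,v}[z]$ with $a\,\omega_\cU\subset\mathcal H$ at $c(v)$. Let $a_0$ be its leading coefficient. For $q\gg0$, the polynomial $au_0^{(q-1)/\ell}$ has degree $m<q$, so for $\eta\in\omega_V$ we have
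\[\Tr_q\bigl(z^{q-1-m}\,a\,u_0^{(q-1)/\ell}\,\eta\wedge dz\bigr)=\Tr_q(a_0\eta)\wedge dz.\]
The claim follows, since $\Tr_q(a_0\omega_V)\supset\tau$.

Put $n=\dim V$ and $\mathcal K=R\mathcal Hom(\tau[n],\omega_V^\bullet)$. Near $c(V\setminus V_0)$, the claim gives a map $\tau\otimes\omega_{\cU/V}\otimes\cL[n+1]\to R\rho_*\omega^\bullet_{\widetilde\cD}$. Its Grothendieck dual is a map from $R\rho_*\cO_{\widetilde\cD}$ to the pull-back of $\mathcal K\otimes\cL^{-1}$. Near $c(T)$ the cover is \'etale, $\mathcal K=\cO_V$, and this map is $f\mapsto\operatorname{tr}_{\cD/\cU}(f/y)$. Apply it to the pull-back of $\theta$ and restrict along $c$. We obtain a class
\[\xi\in H^i(V\setminus V_0,\mathcal K\otimes\cL^{-1})\quad\text{with}\quad \xi|_T=\sum_\zeta\zeta^{-1}\varphi_\zeta^*\theta.\]

The complex $R\Gamma_{V_0}\omega_V^\bullet$ lies in degrees at least $-\dim V_0$. Hence $H^{i+1}_{V_0}(V,\mathcal K\otimes\cL^{-1})=0$, and $\xi$ extends to $V$. The dual of $\Tr_q\colon F^e_*\tau\to\tau$ is a map $\mathcal K\to F^e_*\mathcal K$ which is Frobenius on the smooth locus. It sends $\xi$ into $H^i(V,\mathcal K\otimes\cL^{-q})$. For $q\gg0$, the derived direct image of $\tau\otimes\cL^q$ on $B$ is a sheaf $\mathcal G$, and duality gives
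\[H^i(V,\mathcal K\otimes\cL^{-q})=\operatorname{Ext}^{i-n+\dim B}(\mathcal G,\omega_B)=0.\qedhere\]
\end{proof}

\subsection{A family of Kummer covers}

We apply the lemma to a family in which $\varphi_1=g$ and the other maps $\varphi_\zeta$ are constant.

\begin{proof}[Proof of Theorem \ref{thm:curves}]
We may assume $0<i\leq d$. The symbol $\cN$ denotes a sufficiently ample line bundle on $T$, enlarged as needed, and also its pull-backs.

\emph{Step 1: curves joining $g(t)$ to a fixed point.}
Fix $x\in T$ and put $y_0=g(x)$. Let $X$ be the blow-up of $T\times T\times\bP^1$ at $(x,x,0)$ and $(x,x,\infty)$, with exceptional divisors $D$ and $D'$. The first two projections, followed by $g$, give maps $g_1,g_2\colon X\to Y$ which contract $D\cup D'$ to $y_0$. For $\sigma(t)=(t,x,1)$ we have $g_1\sigma=g$ and $g_2\sigma=y_0$. For $m_0\gg0$, the divisor $A_X=m_0(A\boxtimes A\boxtimes\cO(1))-D-D'$ is very ample, and both pull-backs of each $L_a$ have positive degree with respect to it. Choose a proper closed subset $\Sigma\supset D\cup D'$ outside which both pull-backs of $\bigoplus L_a\to g^*\mathcal T_Y$ are surjective.

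Given $t_0\in T$, there is a flat family of curves $C\subset T\times X$ over $T$, containing the graph of $\sigma$, with two properties:
\begin{itemize}
\item every fibre is an integral complete intersection of multiples of $A_X$, not contained in $\Sigma$;
\item $C_{t_0}$ is smooth at $\sigma(t_0)$.
\end{itemize}
To construct it, cut successively by general sections of $\cN\boxtimes\cO(mA_X)$ vanishing on the graph. On each fibre these give all sections vanishing at $\sigma(t)$. We use Benoist's theorem \cite{Ben11}: for an integral projective variety of dimension at least $2$, the hypersurfaces of degree $m$ which do not cut out an irreducible and generically reduced divisor have codimension at least $m-1$. Containing a given positive-dimensional subvariety of $\Sigma$ imposes more than $m$ conditions. So for $m>d+2$ a general section avoids both failures over every $t$. The fibres are Cohen--Macaulay, hence integral.

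Both $D$ and $D'$ restrict to relatively ample relative Cartier divisors on $C$. Let $\mathcal I_\sigma\subset\cO_C$ be the ideal of the section. For $a\gg0$, there is a map
\[\psi\colon\mathcal I_\sigma(-aD)\to\cO_C\otimes\cN\]
which is an isomorphism at $\sigma(t_0)$. Say that $(C,\psi)$ is \emph{good at $t$} if $C_t$ is smooth at $\sigma(t)$ and $\psi$ is an isomorphism there. This is an open condition on $t$. Allowing repetitions, choose $(C_e,\psi_e)$ for $1\leq e\leq\delta$, such that at least $d+2$ of them are good at each $t\in T$.

\emph{Step 2: attaching the curves to a line.}
Let $B\to T$ be the total space of $(\cN^{-1})^{\oplus\delta}$, with tautological sections $s_e$. We identify $T$ with the zero section. Choose distinct $z_e\in k$ and coordinates $[z:z']$ on $\bP^1$. Let $\Gamma_e\subset C_e\times_TB\times\bP^1$ be defined by the image of
\[(z-z_ez')1_{aD}-z's_e\psi_e\colon\ \mathcal I_\sigma(-aD)\otimes\cO_{\bP^1}(-1)\to\cO.\]
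Write $J_e=\sigma\sqcup aD|_{C_e}$, a finite flat $T$-scheme. Over $T$, the scheme $\Gamma_e$ is the union of $C_e\times\{z_e\}$ and $J_e\times\bP^1$.

The displayed map is a map of flat modules, and it is injective on the fibres over points of $T$. So $\Gamma_e$ is flat over $B$ at the points lying over $T$. For the same reason, at those points it is flat over $B\times(\bP^1\setminus\{z_e\})$. After shrinking $B$ around $T$, the fibre product
\[\cC=\Gamma_1\times_{B\times\bP^1}\dots\times_{B\times\bP^1}\Gamma_\delta\]
is therefore a flat projective family of curves over $B$. It has the section $c=(\sigma,\dots,\sigma,\infty)$, along which it is \'etale over $B\times\bP^1$.

If $(C_e,\psi_e)$ is good at $t$ and $s_e\neq0$, then the equation of $\Gamma_e$ shows that the component of $\cC_{(t,s)}$ through $c$ dominates $C_{e,t}$. Thus, outside a subset of $B$ of codimension at least $d+2$, this component dominates some $C_{e,t}$.

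The restriction $\cC_T$ is the union of the \emph{lines} $\prod_eJ_e\times\bP^1$ and the \emph{bridges} $C_e\times\prod_{e'\neq e}J_{e'}\times\{z_e\}$, with products taken over $T$. Call a line or bridge \emph{main} if all its coordinates in the factors $J_{e'}$ equal $\sigma$. Define $f_2$ to be $y_0$ on all lines and $g_2$ on all bridges. Define $f_1$ in the same way, except that it is $g$ on the main line and $g_1$ on the main bridges. In each case the prescriptions agree set-theoretically on overlaps.

\emph{Step 3: the cyclic cover.}
For $a'\gg0$, let $\mathcal M$ be the tensor product of the pull-backs to $\cC$ of the line bundles $\cO_{C_e}(a'D')$, and let $w_0$ be its canonical section. It does not vanish along $c$ or on the lines. Choose $\ell\geq2$, prime to $p$ and larger than the degree of $\mathcal M$ on the fibres. Choose $w_1,\dots,w_M\in H^0(\cC,\mathcal M\otimes\cN^\ell)$ with the following property: for every $e$ and $t$, those $w_j/w_0$ which are pulled back from $C_e$ span a space of dimension at least $d+2$ on $C_{e,t}$.

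Let $\cB\to B$ be the projective bundle with tautological bundle $\cL$ and homogeneous coordinates $b_0\in H^0(\cL)$ and $b_1,\dots,b_M\in H^0(\cL\otimes\cN^{-1})$. Embed $T$ in $\cB$ by $s=0$ and $b_1=\dots=b_M=0$. Put
\[w=b_0^\ell w_0+\dots+b_M^\ell w_M,\qquad u=w/w_0.\]
Since $\mathcal M$ is nef on the fibres, $u$ has order at least $\ell$ at $c$ on a fibre only if it vanishes on the whole component through $c$. By Step 2 and the choice of the $w_j$, this happens in codimension at least $d+2$ in $\cB$.

Over $\{b_0\neq0\}$, trivialise $\cL$ by $b_0$, and let $\overline\cD\subset\cC\times_B\cB\times\bP^1$ be the divisor given by the homogenisation of $w_0y^\ell=w$. Over $T$ its equation is $w_0(y^\ell-1)=0$. Hence $\overline\cD$ is flat over a neighbourhood of $T$, and $\overline\cD_T$ is the union of $\ell$ copies of $\cC_T$ and of $\{w_0=0\}\times\bP^1$.

Define $\varphi\colon\overline\cD_T\to Y$ to be $f_1$ on the copy $y=1$, to be $f_2$ on the other copies, and to be $y_0$ on $\{w_0=0\}\times\bP^1$. These maps agree set-theoretically on overlaps. They therefore glue to a morphism after composition with a high power $Y\to Y^{(q)}$ of the relative Frobenius. This composition does not affect \'etale cohomology, and we replace $Y$ by $Y^{(q)}$. We then have $\varphi_1=g$ and $\varphi_\zeta=y_0$ for $\zeta\neq1$.

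\emph{Step 4: deforming the map.}
For $q\gg0$, the bundle $\varphi^*\mathcal T_Y$ has no $R^1$ over $T$. To see this, let $\cD'\subset\overline\cD_T$ be the union of the $\ell$ copies of the lines and of $\{w_0=0\}\times\bP^1$. It is the product of $\bP^1$ with a finite $T$-scheme, and $\varphi$ contracts its fibres. So the restriction of $\varphi^*\mathcal T_Y$ to $\cD'$ has no $R^1$. The ideal of $\cD'$ is filtered by sheaves on reduced bridges. On a reduced bridge, $\varphi^*\mathcal T_Y$ receives a map from the sum of the $q$-th powers of the relatively ample bundles $L_a$, and the cokernel has finite support over $T$. Serre vanishing gives the assertion. By base change in top degree, $H^1$ vanishes on every fibre.

It follows that the scheme $W$ of morphisms from the fibres of $\overline\cD$ to $Y$ is smooth over $\cB$ along the copy of $T$ defined by $\varphi$ \cite[II.1.7]{Kol96}. Replace $W$ by a smooth quasi-projective neighbourhood of $T$, of relative dimension $r'$ over $\cB$. Cut it by $r'$ general hypersurfaces of high degree containing $T$. The intersection is smooth along $T$, because the conormal bundle of $T$ in $W$ has rank at least $r'+d$. It is quasi-finite over $\cB$ along $T$, because containing a given positive-dimensional subvariety of a fibre imposes more than $d$ conditions on such hypersurfaces.

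Let $V$ be the normalisation of $\cB$ in the function field of the component through $T$. It is finite over $\cB$, and by Zariski's main theorem it contains a neighbourhood of $T$ in that component. Lemma \ref{lem:lefschetz} applies to $V\to B$, with $\cU$ a neighbourhood of $c$ in $\cC\times_BV$. It shows that a power of Frobenius kills $g^*\theta$ for every $\theta\in H^i(Y,\cO_Y)$. If $\theta$ is fixed by Frobenius, then $g^*\theta=0$.
\end{proof}

\section{Slopes and purely inseparable covers}\label{s:slopes}

Throughout this section, $Y$ is a smooth projective variety of dimension $n\geq1$, $A$ is a very ample divisor, and $\alpha\in N_1(Y)_{\mathbb R}$ is non-negative on effective divisors. Put $\K=k(Y)$ and let $\KK$ be its perfection. The divisor of poles of $g\in\K$ is denoted by $M_g$.

\subsection{Bundles over the perfection}

For each prime divisor $P\subset Y$, the valuation $\ord_P$ extends uniquely to $\KK$. A \emph{bundle} is a finite-dimensional $\KK$-vector space together with a free lattice over each of these valuation rings, such that almost all the lattices are spanned by one basis. A \emph{morphism} is a linear map preserving the lattices. Subspaces, quotients, duals and tensor products carry induced lattices. We define bundles over subfields with perfection $\KK$ in the same way, and compute their slopes after extending scalars to $\KK$.

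The degree of a bundle $V$ is $\sum_P\ord_P(v)(P\cdot\alpha)$, for any non-zero $v\in\det V$, and its slope is $\mu(V)=\deg V/\dim V$. Frobenius pull-back multiplies slopes by $p$. The slopes of subspaces of $V$ are bounded above, and the supremum is attained. Indeed, take a sequence of subspaces of the largest possible dimension whose slopes tend to the supremum. By submodularity of the degree, the slopes of their pairwise sums also tend to it, so the sequence is eventually constant. We thus have Harder--Narasimhan filtrations $V^{\geq t}$, which are preserved by morphisms, and extreme slopes $\mu_{\min}$ and $\mu_{\max}$.

By the theorem of Ramanan and Ramanathan \cite{RR84}, tensor products of symmetric powers of semistable bundles are semistable. Let us recall why their proof applies here. Let $V_i$ be semistable and let $W\subset U=\bigotimes\Sym^{a_i}V_i$. Since $\KK$ is perfect, Kempf's instability flags of $\det W$ in the $V_i$ are defined over $\KK$; they are trivial if $\det W$ is a semistable point. By \cite[Proposition 1.12]{RR84}, a semi-invariant of their stabiliser, with coefficients in $k$ and character prescribed by the weights of the flags, does not vanish on $\det W$. It gives a non-zero morphism from a power of $\det W$ to the line bundle of this character. Semistability of the $V_i$ turns this into $\mu(W)\leq\mu(U)$.

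Consequently $\mu_{\min}$ and $\mu_{\max}$ are additive under tensor products, and $\mu_{\max}(\Sym^aV)=a\mu_{\max}(V)$.

\subsection{Almost nef extensions}

\begin{definition}
Let $\K_1\subset\K_2$ be finitely generated fields over $k$ with perfection $\KK$. We say that $\K_2/\K_1$ is \emph{$\eps$-nef} if restriction of scalars from $\K_2$ to $\K_1$ lowers $\mu_{\min}$ of every bundle by at most $\eps$.
\end{definition}

In a tower of extensions the numbers $\eps$ add up. The space $\Omega_{\K_1/k}$ is a bundle, whose lattices are the modules of differentials of the valuation rings.

\begin{lemma}\label{lem:heightone}
Let $g_1,\dots,g_r\in\K_1$ have independent differentials, spanning a subspace $\cN\subset\Omega_{\K_1/k}$ with $\mu_{\min}(\cN)\geq-\eps$, where $\eps>0$. Then $\K_2=\K_1(g_1^{1/p},\dots,g_r^{1/p})$ is $n\eps$-nef over $\K_1$.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $\KK\otimes_{\K_1}\K_2$, and let $O_1\subset O_2$ be the valuation rings at $P$. Give $\mathfrak m/\mathfrak m^2$ the lattices $\Omega_{O_2/O_1}$. Its Frobenius pull-back is $\cN$. Indeed, it maps to $\Omega_{O_1/k}$ with cokernel $\Omega_{O_1/O_2^p}$, which is free because $O_1$ has a $p$-basis over $O_2^p$. For a bundle $V$ over $\K_2$, the graded pieces of the $\mathfrak m$-adic filtration of $\KK\otimes_{\K_1}V$ receive surjective morphisms from $V\otimes(\mathfrak m/\mathfrak m^2)^{\otimes a}$, with $a<np$. The result follows.
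\end{proof}

Call a field $\K\subset\K'\subset\KK$ \emph{almost nef} if, for every $\eps>0$, every finite subset of $\K'$ lies in an $\eps$-nef extension of $\K$ contained in $\K'$. By Zorn's lemma, there is a maximal almost nef field, and we fix one, $\K'$.

Put $\K_j=\K'\cap\K^{1/p^j}$ and $\Omega=\KK\otimes_{\K'}\Omega_{\K'/k}$. This space has dimension at most $n$. For $j\gg0$ it is a quotient of $\KK\otimes\Omega_{\K_j/k}$, and we denote by $\Omega_j$ the resulting bundle. Its lattices increase with $j$. A subscript $j$ on a subquotient of $\Omega$ refers to the lattices induced by $\Omega_j$.

\begin{lemma}\label{lem:negative}
There is $c>0$ such that $\mu_{\max}(\Omega_j)\leq-c$ for all $j\gg0$.
\end{lemma}

\begin{proof}
We first show that there is no non-zero subspace $\cN\subset\Omega$ which is spanned by differentials of elements of $\K'$ and satisfies $\sup_j\mu_{\min}(\cN_j)\geq0$. Suppose that $dg_1,\dots,dg_r$ is a basis of such a subspace. Given $\eps>0$, choose $j$ with $g_i\in\K_j$ and $\mu_{\min}(\cN_j)\geq-\eps$. If $\K''\subset\K'$ is a sufficiently large finite extension of $\K$, the map $\Omega_{\K_j/k}\to\Omega_{\K''/k}$ factors, over $\KK$, through $\Omega_j$. So the span of the $dg_i$ in $\Omega_{\K''/k}$ has $\mu_{\min}\geq-\eps$. Taking $\K''$ to be $\eps$-nef and applying Lemma \ref{lem:heightone}, we see that $\K'(g_1^{1/p},\dots,g_r^{1/p})$ is almost nef. This contradicts maximality.

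Now suppose that the lemma fails. For each $\eps>0$, the increasing subspaces $\Omega_j^{\geq-\eps}$ have a non-zero limit. This limit is the same subspace $\cN$ for all $\eps\leq\eps_0$, for some $\eps_0>0$. With $\mathcal Q=\Omega/\cN$, we have
\[\sup_j\mu_{\min}(\cN_j)\geq0,\qquad\mu_{\max}(\mathcal Q_j)<-\eps_0.\]

Suppose that $\cN$ is not defined over $\K'$. Let $e\geq1$ be minimal such that $F^{e*}\cN\subset F^{e*}\Omega$ is defined over $\K'$. Its second fundamental form for the canonical connection is a map
\[F^{e*}\cN\otimes F^{e*}\mathcal Q^\vee\to\Omega.\]
In a horizontal basis, its image is spanned by the differentials of the affine coordinates of $F^{e*}\cN$ in the Grassmannian. By minimality of $e$, the image is non-zero. At each $P$, take the Frobenius pull-back of a basis of the lattice of $\Omega_j$, and a chart in which the coordinates are integral. This shows that the map is a morphism from the $j$-th lattices to $\Omega_{j'}$, for $j'\gg j$. For large $j$ its source has positive $\mu_{\min}$. This contradicts the first paragraph.

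So $\cN$ is defined over $\K'$, and its annihilator $\mathcal F=\mathcal Q^\vee$ is spanned by derivations of $\K'$. We show that these are closed under brackets and $p$-th powers. Let $c_{j,P}$ be the supremum, over $j'\geq j$, of the valuation at $P$ of the determinant of $\mathcal Q_j\to\mathcal Q_{j'}$. The degrees of the $\mathcal Q_j$ increase and are bounded above, so
\[\sum_Pc_{j,P}(P\cdot\alpha)\to0,\]
where the sum is over the $P$ with $P\cdot\alpha>0$. Let $\xi$ be a derivation in the lattice of $\mathcal Q_j^\vee$ at $P$. If $\lambda\in\K'$ and $\ord_P\lambda\geq c_{j,P}$, then $\lambda\xi$ preserves the valuation ring of $\K'$ at $P$. Brackets and $p$-th powers of such derivations also preserve this ring. As $c_{j,P}$ lies in the closure of the value group of $\K'$, the bracket map $\mathcal Q_j^\vee\otimes\mathcal Q_j^\vee\to\cN_j^\vee$ has a pole of order at most $2c_{j,P}$ at $P$. If this map were non-zero, we would get
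\[2\eps_0\leq-\mu_{\min}(\cN_j)+2\sum_Pc_{j,P}(P\cdot\alpha),\]
which is false for large $j$. The $p$-th power map $F^*\mathcal Q_j^\vee\to\cN_j^\vee$ is then linear, and it vanishes by the same argument with $p$ in place of $2$.

By Jacobson's correspondence, $\cN$ is spanned by the differentials of the constants of $\mathcal F$. This again contradicts the first paragraph.
\end{proof}

\subsection{The dichotomy}

\begin{theorem}\label{thm:dichotomy}
At least one of the following holds.
\begin{enumerate}
\item[(A)] There is a non-constant $g\in\K$ such that, for every $Q$ and every $\eps>0$, the root $g^{1/Q}$ lies in an $\eps$-nef extension of $\K$.
\item[(B)] $Y$ is acyclic, and there is $C$ such that $M_g\cdot A^{n-1}\leq C\,(M_g\cdot\alpha)$ for all $g\in\K$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $\bigcap_q(\K')^q\neq k$, then a $p$-power of a non-constant element of this field satisfies (A). Assume from now on that $\bigcap_q(\K')^q=k$. We prove (B).

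\emph{Step 1: counting sections.}
Put $r=\dim\Omega$. We claim that there is $C_1$ such that every effective divisor $L$ satisfies
\begin{equation}\label{eq:count}
h^0(Y,L)\leq C_1(1+L\cdot\alpha)^r.
\end{equation}
Let $I$ be the kernel of the multiplication $\K'\otimes_k\K'\to\K'$. Filter $V=\K'\otimes_kH^0(Y,L)$ by $V^a=V\cap I^a$. The $I$-adic topology is also defined by the quotients $\K'\otimes_{(\K')^q}\K'$. The kernel of the map from $V$ to this quotient is defined over $(\K')^q$. Hence $\bigcap_aV^a$ is defined over $k$, and so it is zero.

Give $V$ the trivial lattices. For $j\gg0$, the filtration is already the diagonal filtration over $\K_j$. The valuation rings of $\K_j$ are essentially smooth over $k$, so taking symbols gives injective morphisms
\[V^a/V^{a+1}\to\cO(L)\otimes\Sym^a\Omega_j.\]
By Lemma \ref{lem:negative},
\[0=\deg V\leq\sum_a(L\cdot\alpha-ac)\dim(V^a/V^{a+1}).\]
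Thus the terms with $a\leq2(L\cdot\alpha)/c$ account for at least half of $\dim V$, which proves \eqref{eq:count}.

Taking $L=mA$ gives $r=n$. So $\KK\otimes\Omega_{\K_j/k}\to\KK\otimes\Omega_{\K_{j+1}/k}$ is an isomorphism for $j\gg0$, and therefore $\K_j=\K_{j+1}$. Hence $\K'$ is finite over $\K$, and $\mu_{\max}(\Omega_{\K'/k})\leq-c$.

\emph{Step 2: the inequality.}
Let $g$ be non-constant, and let $m\geq0$ be maximal with $mA^n<M_g\cdot A^{n-1}$. Then $H^0(Y,mA-M_g)=0$. The spaces $g^aH^0(Y,mA)$, for $0\leq a\leq b$, are therefore independent, since the leading coefficient of a relation would vanish along $M_g$. By \eqref{eq:count},
\[(b+1)h^0(Y,mA)\leq C_1(1+mA\cdot\alpha+bM_g\cdot\alpha)^n.\]
This gives a bound, independent of $g$, on every $b$ with $bM_g\cdot\alpha\leq m+1$. The inequality in (B) follows.

\emph{Step 3: acyclicity.}
Let $Y'\to Y$ be a smooth projective model of $\K'$. Let $T_0$ be the $n$-fold fibre product over $Y'$ of the bundle of lines in $\mathcal T_{Y'}$, and put $d=\dim T_0$. The tautological subbundles $L_1,\dots,L_n$ generically span the pull-back of $\mathcal T_{Y'}$.

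No convex combination of $-L_1,\dots,-L_n$ is pseudo-effective. Otherwise, fix an ample $A'$ on $Y'$. By adding a small ample class we would find, for every $\eps>0$, a non-zero section of some $\bigotimes_a\Sym^{m_a}\Omega_{Y'}\otimes\cO(mA')$ with $0<m\leq\eps\sum m_a$. For small $\eps$ this bundle has negative $\mu_{\max}$, a contradiction. So there is $\beta\in N_1(T_0)_{\mathbb R}$ which is positive on all $L_a$ and on all non-zero pseudo-effective classes.

We approximate $\beta$ by complete intersections, following \cite{LX19}. The function $D\mapsto D\cdot\beta-\log\vol(D)$ attains its minimum on the big cone. The volume is differentiable there, with derivative $d\langle D^{d-1}\rangle$ \cite{Cut15}. So at the minimum, $\beta$ is a positive multiple of $\langle D^{d-1}\rangle$. By definition, this class is a limit of push-forwards of classes $H^{d-1}$, with $H$ nef on a birational model. We obtain a birational morphism $T\to T_0$ from a smooth projective variety, and an ample divisor $H$ on $T$, with $L_a\cdot H^{d-1}>0$ for all $a$.

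The map $H^i(Y',\Fp)\to H^i(T,\Fp)$ is an isomorphism, and it is zero for $i>0$ by Theorem \ref{thm:curves}. So $Y'$ is acyclic. Finally, choose $q$ with $\K'\subset\K^{1/q}$ and a smooth projective model $Y''$ of $\K^{1/q}$ mapping to $Y'$. The map $Y''\to Y$ is a birational morphism of smooth varieties followed by a power of Frobenius. It induces an isomorphism on $R\Gamma$, which factors through $R\Gamma(Y')$. Hence $Y$ is acyclic.
\end{proof}

\section{Iterating the trace of Frobenius}\label{s:trace}

In this section we draw two consequences from one generation statement.

Let $(E,\Delta)$ be a projective log Fano model, let $A$ be very ample, and let $M$ be an effective integral divisor. Put $B=\{\Delta\}$ and $\Theta=-K_E-\lfloor\Delta\rfloor$. Then $K_E+\Theta=N-S$, and $\Theta-B$ is ample. Define
\[H_q=q\Theta-\lfloor qB\rfloor-M,\qquad W_q=H^0(E,K_E+H_q).\]

\begin{lemma}\label{lem:generate}
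Suppose that $S\cap N=\emptyset$. Fix $q\gg0$ and a base point free subspace $V\subset H^0(A)$. Then, for every divisor $G'$ and $G=G'+mA$ with $m\gg0$, we have
\begin{align*}
H^0(G+N-S)&=\Tr_q\bigl(1_{\lfloor qB\rfloor}\,1_M\cdot W_q\cdot H^0(G)^q\bigr),\\
H^0(G+N)&=1_S\,H^0(G+N-S)+1_N\,H^0(G),\\
H^0(G+A)&=V\cdot H^0(G).
\end{align*}
\end{lemma}

\begin{proof}
The snc pair $(E,B)$ is strongly $F$-regular. So for $q\gg0$, the trace $F^e_*\cO(K_E+H_q)\to\cO(N-S)$ is surjective, and $K_E+H_q$ is globally generated. With $q$ fixed, Serre vanishing shows that for $m\gg0$ the trace is surjective on sections after twisting by $G$, and that $H^0(K_E+H_q+qG)=W_q\cdot H^0(qG)$. Moreover $H^0(qG)=H^0(G)^q$. The other two equalities follow from Serre vanishing and the surjections $\cO(N-S)\oplus\cO\to\cO(N)$ and $V\otimes\cO\to\cO(A)$.
\end{proof}

\subsection{Extension of sections}

\begin{proposition}\label{prop:extension}
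Let $(Y,E+\Delta)$ be a log Fano model, where $E$ is a projective prime divisor not occurring in $\Delta$. Suppose that $S\cap N\cap E=\emptyset$. Let $A$ be very ample, and let $L=aN-bS+cA$, with integers $a\geq b\geq0$ and $c\geq0$. Then there is $m$ such that $\sigma^jH^0(E,mA)$ lies in the image of $H^0(Y,jL+mA)$, for all $\sigma\in H^0(E,L)$ and all $j\geq0$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:generate} to $(E,\Delta|_E)$, with $M=0$ and with $V$ the image of $H^0(Y,A)$. The divisors $B$, $\Theta=-K_Y-E-\lfloor\Delta\rfloor$ and $H_q$ are defined on $Y$. For $q\gg0$, every element of $W_q$ extends to a section of $K_Y+E+H_q$. The trace $F^e_*\omega_Y(E)\to\omega_Y(E)$ restricts to the trace of $E$.

Write $L=D_1+\dots+D_r$, using $b$ copies of $N-S$, $a-b$ copies of $N$ and $c$ copies of $A$. Put $G_s=mA+D_1+\dots+D_s$. Choose $m$ so large that $H^0(E,G_0)$ extends and that the lemma applies to every $G_s$.

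Suppose that $\sigma^jH^0(E,G_s)$ extends. Then so does $\sigma^jH^0(E,G_{s+1})$, by the lemma and the identity $\Tr_q(\sigma^{jq}v)=\sigma^j\Tr_q(v)$. Since $\sigma H^0(E,G_0)\subset H^0(E,G_r)$, we can also pass from $(j,r)$ to $(j+1,0)$. The proposition follows by induction.
\end{proof}

\subsection{A positivity estimate}

\begin{proposition}\label{prop:height}
Let $(Y,\Delta)$ be a projective log Fano model with $S\cap N=\emptyset$. Let $A$ and $\alpha$ be as in Section \ref{s:slopes}, and let $g$ satisfy Theorem \ref{thm:dichotomy}(A). Then there is $q$ with the following property. If $L=aN-bS+cA$ has a non-zero section, where $a\geq b\geq0$ and $c\geq0$ are integers, then
\[L\cdot\alpha\geq\frac bq\,(M_g\cdot\alpha).\]
\end{proposition}

\begin{proof}
We attach a height to sections and follow it through the previous induction. For a divisor $D$, consider
\[V_{Q,Q'}(D)=\KK\otimes_{\K^Q}\K^{1/Q'}.\]
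We regard it as the restriction of scalars to $\K^Q$ of the line bundle $\cO(D)$ over $\K^{1/Q'}$. For $u\in H^0(Y,D)\subset\K$, put
\[h(u)=\sup_Q\ \inf\bigl\{t\mid 1\otimes u\in V_{Q,Q'}(D)^{\geq-t}\text{ for some }Q'\bigr\}.\]
This function has four properties.

(i) We have $h(u+u')\leq\max(h(u),h(u'))$ and $h(uu')\leq h(u)+h(u')$. The second inequality holds because multiplication is a morphism and $\mu_{\min}$ is additive.

(ii) For $u\neq0$ we have $-D\cdot\alpha\leq h(u)\leq0$. Indeed, $1\otimes u$ lies in all the lattices, and it has non-zero image under the multiplication morphism $V_{Q,Q'}(D)\to\cO(D)$.

(iii) We have $h(1_{M_g})\leq-M_g\cdot\alpha$. Given $Q$ and $\eps$, let $\K_1\ni g^{1/Q}$ be an $\eps$-nef extension of $\K$. Then $\K_1^Q/\K^Q$ is $Q\eps$-nef. Since $g\in\K_1^Q$, the line bundle $\cO(M_g)$, whose lattices are generated by $1$ and $g$, is defined over $\K_1^Q$. Its restriction of scalars to $\K^Q$ has $\mu_{\min}\geq M_g\cdot\alpha-Q\eps$. It maps to $V_{Q,Q'}(M_g)$ for $Q'\gg0$, and the image contains $1\otimes1$. Now let $\eps$ tend to $0$.

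(iv) Let $w\in H^0(K_Y+H)$ lie in $\Tr_{Q'}H^0(K_Y+Q'H)$ for every $Q'$, and let $u\in H^0(qD-H)$. Then $h(\Tr_q(uw))\leq h(u)/q$. Indeed, write $w=\Tr_{Q'}(w')$. The formula
\[\lambda\otimes v\longmapsto\lambda^{1/q}\otimes\Tr_{qQ'}(v^{Q'}w')\]
defines a $q^{-1}$-linear map $V_{qQ,Q'}(qD-H)\to V_{Q,1}(K_Y+D)$. It preserves the lattices, so it sends the part of slopes at least $-t$ into the part of slopes at least $-t/q$. It sends $1\otimes u$ to $1\otimes\Tr_q(uw)$.

Now apply Lemma \ref{lem:generate} to $(Y,\Delta)$ with $M=M_g$. By Fujita vanishing for the kernel of $\Tr_p$, we may choose $q$ so that every $w\in W_q$ satisfies the assumption of (iv). This choice does not depend on $L$. Take $0\neq\sigma\in H^0(Y,L)$, and define $D_s$ and $G_s$ as in the proof of Proposition \ref{prop:extension}.

Consider the maximum of $h$ on $\sigma^jH^0(G_s)$. By (i)--(iv), it drops by at least $(M_g\cdot\alpha)/q$ at each step with $D_{s+1}=N-S$, and it does not increase at the other steps. Hence $h\leq-jb(M_g\cdot\alpha)/q$ on $\sigma^jH^0(mA)$. By (ii), $(jL+mA)\cdot\alpha\geq jb(M_g\cdot\alpha)/q$. Divide by $j$ and let $j$ tend to infinity.
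\end{proof}

\section{$\Fp$-cohomology of log Fano models}\label{s:main}

We prove the following theorem by induction on the dimension, and then deduce Nadel vanishing from it.

\begin{theorem}\label{thm:absolute}
Let $(Y,\Delta)$ be a projective log Fano model.
\begin{enumerate}
\item If $S=0$ and $N$ is rigid, then $Y$ is acyclic.
\item If $S$ is bounded on $Y$, then $R\Gamma_c(Y\setminus S)=0$.
\end{enumerate}
\end{theorem}

\subsection{Adding one divisor}

\begin{proposition}\label{prop:wall}
Let $(Y,E+\Delta)$ be a log Fano model, where $E$ is a projective prime divisor not occurring in $\Delta$. Assume Theorem \ref{thm:absolute} in dimension $\dim Y-1$.
\begin{enumerate}
\item If $S\cap E=\emptyset$ and $N$ is rigid, then $E$ is acyclic.
\item If $S$ is bounded on $E$, then $R\Gamma_c(E\setminus S)=0$. In particular, $E$ meets $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
By adjunction, $(E,\Delta|_E)$ is a projective log Fano model, and $\lfloor\Delta|_E\rfloor=S|_E-N|_E$. Let $A$ be very ample on $Y$, and let $0\neq\sigma\in H^0(E\setminus N,cA)$ with $c\geq1$.

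(1) View $\sigma$ as a section of $aN+cA$ for some $a$. By Proposition \ref{prop:extension} and the rigidity of $N$, the elements of $\sigma^jH^0(E,mA)$ have poles bounded by $(jc+m)CN$. Letting $j$ grow, we see that the poles of $\sigma$ are bounded by $cCN$. So $N|_E$ is rigid, and Theorem \ref{thm:absolute}(1) applies.

(2) By Lemma \ref{lem:separate}, and by Lemma \ref{lem:blowup} applied to $Y$ and to $E$, we may assume that $S\cap N=\emptyset$. Suppose that $\sigma$ vanishes along $bS|_E$. Then it is a section of $aN-bS+cA$ for some $a\geq b$. Proposition \ref{prop:extension} gives elements of $H^0(Y\setminus N,(jc+m)A)$ which are non-zero on $E$ and vanish along $jbS$. Since $S$ is bounded on $E$, we get $jb\leq C(jc+m)$ for all $j$, so $b\leq Cc$. Thus $S|_E$ is non-zero and bounded, and Theorem \ref{thm:absolute}(2) applies.
\end{proof}

\subsection{The absolute case}

\begin{proof}[Proof of Theorem \ref{thm:absolute}]
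In dimension $0$, the first assertion is clear and the second is vacuous. Let $n=\dim Y\geq1$, and assume the theorem in dimension $n-1$. Fix an effective very ample divisor $A$, and write $\deg D=D\cdot A^{n-1}$.

Let $\mathcal P\subset N^1(Y)_{\mathbb R}$ be the closed cone generated by the effective classes and $-N$. If $D\in\mathcal P$ and $\delta>0$, then $D+\delta A+aN$ is big for $a\gg0$. The dual cone $\mathcal P^\vee$ consists of the classes $\alpha$ which are non-negative on effective divisors and vanish on $N$.

\emph{Proof of (1).}
Choose $\alpha$ in the relative interior of $\mathcal P^\vee$. We claim that $M_g\cdot\alpha>0$ for every non-constant $g$. Otherwise $M_g$ vanishes on $\mathcal P^\vee$, so $-M_g\in\mathcal P$. For every $b$, there are then $m\geq1$ and $u\neq0$ such that $u$ and $ug^{mb}$ both lie in $H^0(Y\setminus N,mA)=H^0(Y,m(A+CN))$. This forces $b\deg M_g\leq\deg(A+CN)$, which is absurd for large $b$.

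If $g$ satisfied Theorem \ref{thm:dichotomy}(A), then Proposition \ref{prop:height} with $a=b=1$ and $c=0$ would give $M_g\cdot\alpha=0$. Hence (B) holds, and $Y$ is acyclic.

\emph{Proof of (2).}
By Lemmas \ref{lem:blowup} and \ref{lem:separate}, we may assume that $S\cap N=\emptyset$. Since $S$ is bounded,
\[\eps_0=\min\{\eps\geq0\mid\eps A-S\in\mathcal P\}\]
is positive. Choose $0\neq\alpha\in\mathcal P^\vee$ with $(\eps_0A-S)\cdot\alpha=0$. Then $S\cdot\alpha>0$. We distinguish the two cases of Theorem \ref{thm:dichotomy}.

\emph{Case (A).}
For rational $\eps>\eps_0$, some divisor $aN-bS+cA$ with $a\geq b$ and $c/b=\eps$ has a non-zero section. Proposition \ref{prop:height} gives $(\eps-\eps_0)A\cdot\alpha\geq(M_g\cdot\alpha)/q$, with $q$ independent of $\eps$. Therefore $M_g\cdot\alpha=0$.

By admissible blow-ups $\pi\colon Y'\to Y$, make $g$ a morphism to $\bP^1$. By Lemma \ref{lem:blowup} and proper base change, it suffices to prove that $R\Gamma_c(Y'_z\setminus S')=0$ for each closed point $z\in\bP^1$. By the same lemma, we may blow up further and perturb. So we may assume that $(Y',\Delta')$ is a log Fano model and that the union of its boundary with $Y'_z$ is snc.

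Over an affine neighbourhood $Z$ of $z$, the boundaries $\Delta_\lambda=\Delta'+\lambda g^*z$, for rational $\lambda\geq0$, define log Fano models. After a general perturbation, the components of $Y'_z$ not contained in $S'$ reach coefficient $1$ at distinct values of $\lambda$. Suppose that $E$ does so at $\lambda$, and write $\lfloor\Delta_\lambda-E\rfloor=S_\lambda-N_\lambda$. The sets $E\setminus S_\lambda$ stratify $Y'_z\setminus S'$. By Proposition \ref{prop:wall}(2), it remains to show that $S_\lambda$ is bounded on $E$.

Let $A'$ be ample on $Y'$, and let $u\neq0$ be a section of $mA'$ on $g^{-1}(Z)\setminus N_\lambda$. As a rational section of $m\pi_*A'$ on $Y$, it has poles only along $N$ and along components of members of the pencil defined by $g$. All these divisors have degree $0$ on $\alpha$. Choose a component $P$ of $S$ with $P\cdot\alpha>0$. Then $\ord_P(u)(P\cdot\alpha)\leq m\,\pi_*A'\cdot\alpha$. The strict transform of $P$ dominates $\bP^1$ and is a component of $S_\lambda$, so this is the required bound.

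\emph{Case (B).}
Here $Y$ is acyclic, so we have to show that $S$ is acyclic. We do this by lowering the boundary.

We first find an ample $\bQ$-divisor of the form
\begin{equation}\label{eq:G}
G=S+N_1-aN,\qquad N_1\geq0,\quad N_1\cdot\alpha=0,\quad a\geq0.
\end{equation}
For rational $\eps>\eps_0$, choose an effective divisor $D_\eps\sim_\bQ\eps A-S+a_\eps N$ with $a_\eps\geq0$. Then $D_\eps\cdot\alpha=(\eps-\eps_0)A\cdot\alpha$. Let $D_\eps^+$ be the part of $D_\eps$ supported on prime divisors of positive degree on $\alpha$. For $\eps_0<\eps'<\eps$, the divisor
\[D_\eps-D_{\eps'}-(\eps-\eps')A-(a_\eps-a_{\eps'})N\]
is $\bQ$-principal. Its positive part has degree at most $D_\eps\cdot\alpha$ on $\alpha$. By (B), this positive part has $\deg=O(\eps-\eps_0)$. As $\eps'\to\eps_0$, the coefficient in $D_{\eps'}$ of each component of $D_\eps^+$ tends to $0$. It follows that $\deg D_\eps^+=O(\eps-\eps_0)$. Since $\eps_0>0$, the divisor $\eps A-D_\eps^+$ is ample for $\eps$ close to $\eps_0$. So \eqref{eq:G} holds with $N_1=D_\eps-D_\eps^+$ and $a=a_\eps$.

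Let $\pi\colon Y'\to Y$ be an admissible sequence of blow-ups resolving the supports of $\Delta$ and $G$. Let $(Y',\Delta')$ be a log Fano model given by Lemma \ref{lem:blowup}, and consider the log Fano models with boundaries
\[\Delta_\lambda=\Delta'-\lambda\pi^*G,\qquad0\leq\lambda\leq1.\]
After a general perturbation of $\Delta'$, no coefficient equals $1$ at $\lambda=0$, and at most one equals $1$ at any other $\lambda$. We make three observations.
\begin{itemize}
\item All components of $S'$ map into $S$. Every component which maps into $S$ has strictly decreasing coefficient, because $S\cap N=\emptyset$. At $\lambda=1$ this coefficient is less than $1$, because $\Delta-G\leq\{\Delta\}$ near $S$.
\item A component with strictly increasing coefficient maps into $N$. So it is disjoint from $\pi^{-1}(S)$.
\item Every component of $\Delta_\lambda$ with negative coefficient is $\pi$-exceptional or maps into $N\cup N_1$.
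\end{itemize}
Suppose that $E$ has coefficient $1$ at $\lambda$, and write $\lfloor\Delta_\lambda-E\rfloor=S_\lambda-N_\lambda$. Let $A'$ be an effective ample divisor on $Y'$, and let $0\neq u\in H^0(Y'\setminus N_\lambda,mA')$. By the third observation, $M_u\cdot\alpha=O(m)$, so $\deg M_u=O(m)$ by (B). Hence the zeros and poles of $u$ on $Y'$ have order $O(m)$. This shows that $N_\lambda$ is rigid, and that $S_\lambda$ is bounded on $E$ if it is non-zero.

Now increase $\lambda$ from $0$, until no coefficient is at least $1$. No new component can reach coefficient $1$ during this process. It would be disjoint from $S_\lambda\neq0$ by the second observation, contrary to Proposition \ref{prop:wall}(2). So the components of $S'$ drop out one at a time, and by the first observation they have all done so before $\lambda=1$. By Proposition \ref{prop:wall}(2), removing any of them except the last does not change the cohomology of the union. The last one is acyclic by Proposition \ref{prop:wall}(1).

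Thus $S'$ and $Y'$ are both acyclic, and $R\Gamma_c(Y\setminus S)=R\Gamma_c(Y'\setminus S')=0$.
\end{proof}

\subsection{The relative case}

\begin{theorem}\label{thm:relative}
Let $(X,\Delta)$ be a pair, and let $j\colon X\setminus\Nklt(X,\Delta)\to X$ be the inclusion.
\begin{enumerate}
\item If $\pi\colon Y\to X$ is a projective log resolution and $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$, then $R\pi_*j_{\Delta_Y!}\Fp=j_!\Fp$.
\item Let $f\colon X\to Z$ be projective with $f_*\cO_X=\cO_Z$, and suppose that $-(K_X+\Delta)$ is $f$-nef and $f$-big. Then $Rf_*j_!\Fp$ is the extension by zero of the constant sheaf $\Fp$ on $Z\setminus f(\Nklt(X,\Delta))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f$ be as in (2), let $z\in Z$ be a closed point, and write $\lfloor\Delta_Y\rfloor=S-N$. We prove that
\begin{equation}\label{eq:fibre}
R\Gamma_c(Y_z\setminus S)=\begin{cases}\Fp&\text{if }S\cap Y_z=\emptyset,\\0&\text{otherwise.}\end{cases}
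\end{equation}
By proper base change, the case $f=\mathrm{id}$ gives (1), and the general case then gives (2).

We may assume that $Z$ is affine. By Lemma \ref{lem:blowup}, we are free to blow up and perturb. So we may assume that $\mathfrak m_z\cO_Y=\cO_Y(-G)$ if $\dim Z>0$, where $G$ has snc support together with $\Delta_Y$. By Kodaira's lemma, we may also assume that $(Y,\Delta_Y)$ is a log Fano model.

Let $A$ be ample on $Y$, and choose a Cartier divisor $A_X$ on $X$ with $A\leq\pi^*A_X$. A section of $mA$ with poles along exceptional divisors lies in $H^0(X,mA_X)$. Hence every effective $\pi$-exceptional divisor is rigid. This applies to $N$, because $\Delta\geq0$. If $Z$ is a point, it follows that $S$ is bounded when it is non-zero, and Theorem \ref{thm:absolute} gives \eqref{eq:fibre}.

Suppose that $\dim Z>0$. The case $\dim Y=1$ is trivial, so let $n=\dim Y\geq2$. Since $-G$ is nef over $Z$, the boundaries $\Delta_\lambda=\Delta_Y+\lambda G$ define log Fano models for rational $\lambda\geq0$. After a general perturbation, the components $E$ of $Y_z$ not contained in $S$ reach coefficient $1$ one at a time. At such a time, write $\lfloor\Delta_\lambda-E\rfloor=S_\lambda-N_\lambda$. The divisor $N_\lambda$ is exceptional, hence rigid.

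We claim that $S_\lambda$ is bounded on $E$ if it meets $Y_z$. By rigidity, it suffices to consider sections $u$ of $mL$, for a fixed divisor $L$. Let $P$ be a component of $Y_z$, and let $P'\neq P$ be a prime divisor meeting it. Intersecting the divisor of $u$ with $\gamma=P\cdot A^{n-2}$ gives
\[mL\cdot\gamma\geq\ord_P(u)\,P\cdot\gamma+\ord_{P'}(u)\,P'\cdot\gamma,\qquad P'\cdot\gamma>0.\]
So $\ord_{P'}(u)=O(m+\ord_P(u))$. As $Y_z$ is connected, a chain of its components joins $E$ to a component of $S_\lambda$. This proves the claim.

The sets $E\setminus S_\lambda$ stratify $Y_z\setminus S$. By Proposition \ref{prop:wall}, each of them has $R\Gamma_c=0$, with one exception: if $S\cap Y_z=\emptyset$, the first one is an acyclic projective variety. This proves \eqref{eq:fibre}.
\end{proof}

Theorem \ref{thm:nadel} follows from Theorem \ref{thm:relative}(2), by Stein factorisation and the Riemann--Hilbert correspondence.

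\section{Fano type morphisms and klt singularities over $F$-finite fields}\label{s:appl}

We now let $k$ be any $F$-finite field, and reduce to the algebraically closed case by spreading out.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f\colon X\to Z$ be projective, let $(X,\Delta)$ be klt with $-(K_X+\Delta)$ $f$-ample, and let $\pi\colon Y\to X$ be a projective log resolution. We show that $R^if_*\cO_X\sim_F0$ and $R^i\pi_*\cO_Y\sim_F0$ for $i>0$. This contains the first part of Conjecture \ref{conj}. It also contains the second: a local ring of klt type is a local ring of a klt pair, because the non-klt locus is closed, and we may take $f=\mathrm{id}$.

All the data, including the components of the snc divisor, descend to a finitely generated subfield $k_0\subset k$. Regularity and normality descend along field extensions, and dualising sheaves commute with them. So over $k_0$ we again have a log resolution with the same discrepancies.

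Spread out over a smooth $\Fp$-variety with function field $k_0$. After shrinking it, the total spaces form a log resolution of a klt pair whose log anticanonical divisor is relatively ample. These properties survive base change to $\overline{\mathbb F}_p$. After passing to connected components and to the Stein factorisation, Theorem \ref{thm:relative} and the Riemann--Hilbert correspondence give both vanishing statements there. Nilpotence of Frobenius on higher direct images is insensitive to field extensions and is preserved by localisation. So both statements hold over $k_0$, and hence over $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
(1) For $\Fp$-rational singularities, Frobenius--stable GR vanishing is equivalent to being Cohen--Macaulay up to nilpotence \cite[Proposition 3.9]{BBK}. Strongly $F$-regular singularities are Cohen--Macaulay, and they are of klt type by \cite{SS10}.

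(2) By Fulton's trace formula \cite{Ful78}, $\#X(k)$ is congruent modulo $p$ to the alternating sum of the traces of the $k$-linear Frobenius on the groups $H^i(X,\cO_X)$. By Theorem \ref{thm:main}, only $H^0(X,\cO_X)=k$ contributes.

(3) We argue as in \cite[Section 7]{BBK}. Write $L=f^*A$, where $f\colon X\to Z$ is birational, $Z$ is normal and $A$ is ample. Since $-(K_X+\Delta)$ is $f$-nef and $f$-big, $f$ is of Fano type. By Theorem \ref{thm:main}, the Leray spectral sequence and Serre vanishing,
\[\varinjlim_eH^i(X,L^{p^e})=\varinjlim_eH^i(Z,A^{p^e})=0\qquad\text{for }i>0.\]
As $H^i(X,L)$ is finite-dimensional, a single power of Frobenius kills it.
\end{proof}

\begin{thebibliography}{dFKX17}

\bibitem[BBK]{BBK} J.~Baudin, F.~Bernasconi and T.~Kawakami, \emph{The Frobenius--stable version of the Grauert--Riemenschneider vanishing theorem fails}, arXiv:2312.13456.

\bibitem[Ben11]{Ben11} O.~Benoist, \emph{Le th\'eor\`eme de Bertini en famille}, Bull. Soc. Math. France \textbf{139} (2011).

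\bibitem[BM16]{BM16} F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation theory in algebraic geometry, Springer, 2016.

\bibitem[Bos01]{Bos01} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001).

\bibitem[BP09]{BP09} G.~B\"ockle and R.~Pink, \emph{Cohomological theory of crystals over function fields}, EMS Tracts in Mathematics 9, 2009.

\bibitem[BST15]{BST15} M.~Blickle, K.~Schwede and K.~Tucker, \emph{$F$-singularities via alterations}, Amer. J. Math. \textbf{137} (2015).

\bibitem[CR11]{CR11} A.~Chatzistamatiou and K.~R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory \textbf{5} (2011).

\bibitem[CT19]{CT19} P.~Cascini and H.~Tanaka, \emph{Purely log terminal threefolds with non-normal centres in characteristic two}, Amer. J. Math. \textbf{141} (2019).

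\bibitem[Cut15]{Cut15} S.~D.~Cutkosky, \emph{Teissier's problem on inequalities of nef divisors}, J. Algebra Appl. \textbf{14} (2015).

\bibitem[dFKX17]{dFKX17} T.~de Fernex, J.~Koll\'ar and C.~Xu, \emph{The dual complex of singularities}, Adv. Stud. Pure Math. \textbf{74} (2017).

\bibitem[Elk81]{Elk81} R.~Elkik, \emph{Rationalit\'e des singularit\'es canoniques}, Invent. Math. \textbf{64} (1981).

\bibitem[Esn03]{Esn03} H.~Esnault, \emph{Varieties over a finite field with trivial Chow group of 0-cycles have a rational point}, Invent. Math. \textbf{151} (2003).

\bibitem[Ful78]{Ful78} W.~Fulton, \emph{A fixed point formula for varieties over finite fields}, Math. Scand. \textbf{42} (1978).

\bibitem[GHS03]{GHS03} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[GNT19]{GNT19} Y.~Gongyo, Y.~Nakamura and H.~Tanaka, \emph{Rational points on log Fano threefolds over a finite field}, J. Eur. Math. Soc. \textbf{21} (2019).

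\bibitem[HM07]{HM07} C.~D.~Hacon and J.~McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. \textbf{138} (2007).

\bibitem[JLR26]{JLR26} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, arXiv:2611.25068.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[LX19]{LX19} B.~Lehmann and J.~Xiao, \emph{Positivity functions for curves on algebraic varieties}, Algebra Number Theory \textbf{13} (2019).

\bibitem[NT20]{NT20} Y.~Nakamura and H.~Tanaka, \emph{A Witt Nadel vanishing theorem for threefolds}, Compos. Math. \textbf{156} (2020).

\bibitem[Pat14]{Pat14} Zs.~Patakfalvi, \emph{Semi-positivity in positive characteristics}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\bibitem[P\u au07]{Pau07} M.~P\u aun, \emph{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. \textbf{76} (2007).

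\bibitem[RR84]{RR84} S.~Ramanan and A.~Ramanathan, \emph{Some remarks on the instability flag}, Tohoku Math. J. \textbf{36} (1984).

\bibitem[Sch14]{Sch14} K.~Schwede, \emph{A canonical linear system associated to adjoint divisors in characteristic $p>0$}, J. Reine Angew. Math. \textbf{696} (2014).

\bibitem[Siu98]{Siu98} Y.-T.~Siu, \emph{Invariance of plurigenera}, Invent. Math. \textbf{134} (1998).

\bibitem[SS10]{SS10} K.~Schwede and K.~E.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. \textbf{224} (2010).

\bibitem[WW26]{WW26} J.~Waldron and J.~Witaszek, \emph{An irregular smooth Fano fourfold in positive characteristic}, arXiv:2609.29924.

\end{thebibliography}

\end{document}
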